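\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[letterpaper,margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{HMC}{Howard's Main Conjecture}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sL}{\mathscr L}
\newcommand{\rb}{\bar\rho}
\newcommand{\one}{\mathbf 1}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\Gal}{Gal}
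\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{On Howard's main conjecture at supersingular and ramified primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Heegner point main conjecture of Perrin-Riou and Howard for semistable elliptic curves at every good prime $p\ge5$ with surjective residual representation, under the generalized Heegner hypothesis and a mild condition at the inert bad primes. The prime $p$ may be ordinary or supersingular, and it may be split, inert or ramified in the imaginary quadratic field. For curves of arbitrary conductor we prove one divisibility, and show that equality depends only on $E[p]$. The main ingredients are an exact formula for the quotient of the two sides, and an identity of toric periods which moves the problem to a field where $p$ splits.
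\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/\Q$ be an elliptic curve of conductor $N$, let $K$ be an imaginary quadratic field of discriminant $D$ prime to $N$, and let $p\ge5$ be a prime of good reduction. Write $T$ for the $p$-adic Tate module of $E$, and $\Gamma$ for the Galois group of the anticyclotomic $\Z_p$-extension $K_\infty/K$. Put $\Lambda=\Z_p[[\Gamma]]$, $\T=T\otimes\Lambda$ and $\A=\Hom(\T,\mu_{p^\infty})$. When $E/K$ has root number $-1$, the Heegner points of $p$-power conductor give a class $\kappa$ in a Selmer group $H^1_\cF(K,\T)$. Perrin-Riou's conjecture \cite{PR}, in the form given by Howard \cite{How04a,How04b}, predicts that
\[
\Char(X_\tor)=\Char\bigl(H^1_\cF(K,\T)/\Lambda\kappa\bigr)^2,
\]
where $X$ is the Pontryagin dual of the corresponding Selmer group of $\A$.

Howard proved one divisibility for ordinary $p$. Zanarella \cite{Zan} showed that equality follows from the primitivity of Kolyvagin's system, provided that $p\nmid D$, that $p$ is not anomalous, and that $p$ splits in $K$ if it is supersingular. With Zhang's theorem \cite{Zha} this gives the conjecture for such ordinary $p$, under ramification hypotheses on $E[p]$ which make the Tamagawa numbers at split primes prime to $p$; see also \cite{BCK}. For split ordinary primes these hypotheses were removed by Sweeting \cite{Swe} and by Burungale--Castella--Skinner \cite{BCS}. Split supersingular primes are treated by Castella--Wan \cite{CW}.

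Less is known when $p$ does not split. Inert primes are studied in \cite{BLV,BBL} under ramification hypotheses of Zhang's type. Castella--Sano \cite{CS} and Lei--Zhao \cite{LZ} relate the conjecture at inert primes to Kolyvagin's conjecture. For $p\mid D$, Lei--Neamti \cite{LN} prove one divisibility for potentially ordinary forms. At supersingular primes dividing $D$, the only signed anticyclotomic main conjecture known to us is the one for CM curves in \cite{BKNO}.

This paper has two aims. The first is to formulate the conjecture at every good prime, and to find a primitivity condition equivalent to it with no restriction on $a_p$, on the splitting of $p$, or on Tamagawa numbers. The second is to prove that condition for semistable curves.

\subsection{Main results}
Assume $D<-4$, and let $\chi_K$ be the quadratic character of $K$. Write $N=N^+N^-$, where the primes dividing $N^+$ split in $K$ and those dividing $N^-$ are inert. Throughout the paper we assume:
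\begin{align}
&N^-\text{ is a square-free product of an even number of primes},\tag{Heeg}\label{Heeg}\\
&\rb\colon G_\Q\to\operatorname{Aut}(E[p])\text{ is surjective},\tag{surj}\label{surj}\\
&\rb\text{ is ramified at each }q\mid N^-\text{ with }q\equiv\pm1\bmod p.\tag{CR}\label{CR}
\end{align}
We allow $p$ to divide $D$ and the class number of $K$.

At $w\nmid p$ the local condition $\cF_w$ is all of $H^1(K_w,\T)$. At an ordinary $p$ it is Greenberg's condition. At a supersingular $p$ we fix a sign $\epsilon$, and the local condition and the class $\kappa$ are built from the points of conductor $p^n$ with $(-1)^n=\epsilon$; see \S\ref{ss:local}. Both signs are allowed, except that we take $\epsilon=+$ when $p$ is inert (the other class then has an exceptional zero). The local conditions for $\A$ are the exact annihilators of the $\cF_w$.

\begin{HMC}
The $\Lambda$-module $H^1_\cF(K,\T)$ is torsion-free of rank one, and there is a torsion $\Lambda$-module $M$ such that
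\begin{enumerate}
\item $\Char(M)$ is stable under the involution $\gamma\mapsto\gamma^{-1}$,
\item $X$ is pseudo-isomorphic to $\Lambda\oplus M\oplus M$,
\item $\Char(M)=\Char(H^1_\cF(K,\T)/\Lambda\kappa)$.
\end{enumerate}
\end{HMC}

Let $Q$ be the product of the primes $q\Vert N^+$ at which $\rb$ is unramified, and put $N_0=N^+/Q$. Let $m$ be a product of an odd number of admissible primes (\S\ref{ss:gen}). On the definite Shimura set of discriminant $N^-m$ and level $N_0$ there is a mod $p$ eigenfunction attached to $\rb$, unique up to a scalar. Let $\bar\cP_m$ be the sum of its values on a Galois orbit of CM points of conductor one. We say that $\rb$ is \emph{primitive over $K$} if some $\bar\cP_m$ is nonzero. This depends only on $\rb$, $K$ and $N^-$.

\begin{mainthm}\label{A}
The rank statement and parts (1) and (2) of Howard's Main Conjecture hold, and $\Char(M)$ divides $\Char(H^1_\cF(K,\T)/\Lambda\kappa)$. Equality holds if and only if $\rb$ is primitive over $K$.
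\end{mainthm}

Our main result is the following.

\begin{mainthm}\label{B}
If $E$ is semistable, then $\rb$ is primitive over $K$, and Howard's Main Conjecture holds.
\end{mainthm}

For semistable $E$, \eqref{surj} holds for all $p\ge11$ \cite[Theorem 4]{Maz}, and \eqref{CR} is empty when $N^-=1$. So under the classical Heegner hypothesis the conjecture holds for a semistable curve at \emph{every} good prime $p\ge11$. The principal new cases are the inert supersingular primes, and the primes dividing $D$ of either reduction type.

For curves of any conductor we also obtain a criterion in rank one. Let $y_K\in E(K)\otimes\Z_p$ be the Heegner point, for a parametrization that is surjective on $p$-adic Tate modules, and let $c_q$ be the Tamagawa number of $E$ at $q$.

\begin{mainthm}\label{C}
If $y_K\ne0$, then Howard's Main Conjecture holds if and only if
\[
\ord_p\#\mathrm{Sha}(E/K)[p^\infty]=2\ord_p[E(K)\otimes\Z_p:\Z_py_K]-2\sum_{q\mid N^+}\ord_pc_q.
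\]
\end{mainthm}

For $N^-=1$ this identity is the $p$-part of the Birch and Swinnerton-Dyer formula for $E/K$. A proof of that formula for all curves over $\Q$ of analytic rank at most one has been announced in \cite{OAI}; we do not use it.

\begin{remark}
We do not prove Theorem \ref{B} for all conductors. Semistability is used only to apply Theorem \ref{CLW} and Proposition \ref{Zhang}. We also do not treat the second sign at inert supersingular primes.
\end{remark}

\subsection{Proof outline and organization of the paper}
We use the bipartite Euler systems of Bertolini--Darmon \cite{BD} and Howard \cite{How06}, as in \cite{BCK,Swe}. Section \ref{s:bip} recalls the formalism and defines the local conditions, and Section \ref{s:heeg} constructs the systems. The local points needed at nonsplit supersingular primes are built in the appendix from quasi-canonical lifts. This idea is due to Burungale--Kobayashi--Ota \cite{BKO} in the inert case.

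Let $c\in\Frac\Lambda$ be the quotient of the two sides of the conjecture. In Section \ref{s:control} we compute the valuation of $c$ at almost every character: it is twice the divisibility index of the Euler system, minus local terms. Determinants of Selmer complexes are used in this way in \cite{CS}. Near the prime $(p)$ of $\Lambda$, the Tamagawa terms cancel against the Euler factors that appear on lowering the level, in the spirit of \cite{GV,PW}. This gives Theorem \ref{A}.

Section \ref{s:BDP} proves Theorem \ref{B}. We choose a second imaginary quadratic field $K'$ in which $p$ splits. For a level-raised eigenform, the product of two toric periods over $K$ equals, up to sign, the product of two toric periods over $K'$. All four are integral, so it is enough to show that the last two are units. We deduce this from the divisibility of Castella--Liu--Wan \cite{CLW} on the branch of a genus character. A biquadratic field is also used in \cite{BCS}, for a different purpose. We need the vanishing of a $\mu$-invariant on a branch not covered by \cite{Bur}, and we derive it from Honda theory and equidistribution.

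\section{Howard's bipartite Euler systems}\label{s:bip}

\subsection{Generalities}\label{ss:gen}
Let $f_E$ be the newform of $E$. Since $p\ge5$, the integer $N_0$ is the $N^+$-part of the Artin conductor of $\rb$. By level lowering and raising \cite{DT}, there is a newform $f_0$ of weight two, trivial character and level $N_0N^-$ with residual representation $\rb$. Let $\cO$ be a $p$-adic integer ring containing its coefficients, with uniformizer $\varpi$ and residue field $\F$.

Until the end of Section \ref{s:control}, $f$ denotes $f_E$ or, if $p$ is ordinary, either of $f_E$ and $f_0$. We write $T$ for its Galois lattice over $\cO$, and take $\Lambda=\cO[[\Gamma]]=\cO[[Y]]$. Extending scalars does not affect the conjecture. The Weil pairing and complex conjugation make $\T$ conjugate self-dual, so there are $\Lambda$-bilinear local pairings between $H^1(K_w,\T)$ and $H^1(K_{\bar w},\T)$.

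Let $I\subset\cO$ be a nonzero proper ideal. A prime $\ell\nmid pND$ is \emph{$I$-admissible} if it is inert in $K$, $\ell\not\equiv\pm1\bmod p$, and $a_\ell\equiv\epsilon_\ell(\ell+1)\bmod I$ for a sign $\epsilon_\ell$. Then $H^1(K_\ell,T/I)=H^1_\ur\oplus H^1_{\ord}$, where $H^1_{\ord}=H^1(K_\ell,(\cO/I)(1))$, and both summands are free of rank one over $\cO/I$. \emph{Admissible} means $\varpi$-admissible. Let $\cN$ be the set of square-free products of admissible primes, and $\cN_k$ the subset formed from primes that are $p^k$-admissible for both $f_E$ and $f_0$. We call $m\in\cN$ \emph{even} or \emph{odd} according to its number of prime factors.

\begin{lemma}\label{cheb}
Let $F$ be $K$, or $KK'$ with $K'$ imaginary quadratic of discriminant prime to $pND$. Let $\eta_1,\eta_2$ be characters of $\Gal(F/\Q)$ with the same sign $\eta_i(-1)=e$, and let $c_i\in H^1(\Q,\rb\otimes\eta_i)\otimes\bar\F_p$ be nonzero. For every $k$ there are infinitely many primes $\ell\in\cN_k$ such that Frobenius at $\ell$ is complex conjugation on $F$, $\epsilon_\ell=e$, and $\loc_\ell c_i\neq0$ for $i=1,2$.
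\end{lemma}
\begin{proof}
Let $F_k/F$ be cut out by the representations of $f_E$ and $f_0$ modulo $p^k$. The field $F\cap\Q(E[p])$ is $\Q$, unless $K=\Q(\sqrt{-p})$, in which case $p\ge7$. So there is $g\in G_\Q$ that acts on $F$ as complex conjugation and on $E[p]$ with eigenvalues $e$ and $ea$, where $a\ne\pm1$. Replacing $g$ by a $p$-power of itself, we make its order on $F_k$ prime to $p$. Primes with Frobenius $g$ on $F_k$ then lie in $\cN_k$ and have sign $e$.

In the same way, $\Gal(F_k/F)$ contains an element acting as $-1$ on both representations. It is central in $\Gal(F_k/\Q)$, so $c_i$ restricts to a nonzero homomorphism on $G_{F_k}$, whose image spans $\rb\otimes\bar\F_p$. Hence the set of $h\in G_{F_k}$ with $c_i(hg)\in(g-1)(\rb\otimes\eta_i\otimes\bar\F_p)$ is empty or a coset of index at least $p$. Two such sets do not cover $G_{F_k}$, and we conclude by Chebotarev's theorem.
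\end{proof}

\subsection{Local conditions at $p$}\label{ss:local}
Let $K[n]$ be the ring class field of conductor $n$, and $K^{(n)}=K_\infty\cap K[p^n]$. Then $[K^{(n+1)}:K^{(n)}]=p$ for $n\ge1$, while $[K^{(1)}:K^{(0)}]$ is $p$ if $p\mid D$ and $1$ otherwise. Put $\omega_n=(1+Y)^{[K^{(n)}:K]}-1$ and $\nu_n=\omega_n/\omega_{n-1}$. We normalize the action on $\T$ so that Shapiro's isomorphism $H^1(K^{(n)},T)=H^1(K,\T/\omega_n)$ is $\Lambda$-linear. Corestriction is then reduction, and restriction from $K^{(n-1)}$ is multiplication by $\nu_n$. We write $K_p=K\otimes\Q_p$.

A \emph{norm system} is a sequence $(z_n)_{n\ge0}$ with
\[
\Tr z_{n+1}=a_pz_n-z_{n-1}\qquad(n\ge1).
\]
Here $z_n$ lies in $H^1(K,\T/(I,\omega_n))$, or in $H^1(K_p,\T/(I,\omega_n))$, or in $\Lambda/(I,\omega_n)$, and $I=0$ is allowed. We attach to it a limit $z_\infty$ with coefficients in $\T/I$, or in $\Lambda/I$.

If $p$ is ordinary, let $\alpha$ be the unit root of $x^2-a_px+p$, and put $z_\infty=\varprojlim\alpha^{-n}(z_n-\alpha^{-1}z_{n-1})$. Let $T^+\subset T$ be the line with unramified quotient $T^-$. The local condition is $L=H^1(K_p,\T^+)\subset H^1(K_p,\T)$.

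If $p$ is supersingular, then $a_p=0$. Let $\tilde\omega_n$ be the product of the $\nu_j$ with $1\le j\le n$ and $j\not\equiv n\bmod2$. There is a unique $z_\infty$ with
\[
z_n\equiv(-1)^{\lfloor n/2\rfloor}\tilde\omega_nz_\infty\bmod\omega_n\qquad\text{whenever }(-1)^n=\epsilon.
\]
Indeed $z_n\equiv-\nu_{n-1}z_{n-2}\bmod\omega_{n-1}$, so by induction $z_n$ vanishes modulo $\tilde\omega_n$. As $E[p]$ has no invariants over $K$ or over the factors of $K_p$, we can divide $z_n$ uniquely by $\tilde\omega_n$, obtaining a class modulo $\omega_n/\tilde\omega_n$. These classes are compatible up to the indicated signs.

The same absence of invariants shows that $H=H^1(K_p,\T)$ is free of rank four, that it commutes with base change, and that the local pairing on it is perfect. Let $\mathcal E_n\subset H/\omega_n$ be the Kummer image of $E(K^{(n)}\otimes\Q_p)$, and put
\[
L=\{z\in H:\ \tilde\omega_nz\bmod\omega_n\text{ lies in }\mathcal E_n\text{ whenever }(-1)^n=\epsilon\}.
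\]
This is Kobayashi's condition \cite{Kob} when $p$ splits, and the analogue of Rubin's \cite{Rub} when $p$ is inert.

\begin{proposition}\label{local}
Let $p$ be supersingular. Then $L$ is a direct summand of $H$ of rank two, equal to its own orthogonal complement. The limit of a norm system with $z_n\in\mathcal E_n/p^k$ lies in $L/p^k$.
\end{proposition}
\begin{proof}
Let $z,d\in H/p^k$ both satisfy the condition defining $L$ modulo $p^k$. Kummer images are isotropic, so $\tilde\omega_n^2\langle z,d\rangle\in(p^k,\omega_n)$. Suppose that $\langle z,d\rangle\ne0$, and write it as $\varpi^ja$ with $a\not\equiv0\bmod\varpi$. Since $\Lambda/\omega_n$ is free over $\cO$, we get $\tilde\omega_n^2a\in(\varpi,\omega_n)$. So $a\bmod\varpi$ vanishes to order at least
\[
\deg\omega_n-2\deg\tilde\omega_n\ge(1-2/p)\deg\omega_n
\]
for infinitely many $n$, which is absurd. Thus $\langle z,d\rangle=0$.

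By Proposition \ref{points}, $L$ contains two elements that are independent modulo the maximal ideal of $\Lambda$. They span an isotropic direct summand $L'$ of rank two, so $L'=L'^\perp$. By the first paragraph $L\subset L'^\perp$, and the same holds for every $z$ as above modulo $p^k$.
\end{proof}

\subsection{Principal Artinian rings}
Let $\bar R$ be a proper quotient of a $p$-adic integer ring with uniformizer $\pi$. Consider a conjugate self-dual deformation of $\rb|_{G_K}$ over $\bar R$, with a cartesian self-dual Selmer structure. Fix a set of primes that are admissible for this deformation and detect every nonzero residual class; Lemma \ref{cheb} provides such sets. Let $\Sel_m$ be the Selmer group with the condition $H^1_{\ord}$ at the primes dividing $m$.

A \emph{bipartite Euler system} consists of classes $\kappa_m\in\Sel_m$ for even $m$ and elements $\lambda_m\in\bar R$ for odd $m$. They are required to satisfy $\loc_\ell\kappa_m=\lambda_{m\ell}$ and $\loc_\ell\kappa_{m\ell}=\lambda_m$, up to units. The system is \emph{free} if each $\kappa_m$ lies in a free submodule of rank one.

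\begin{theorem}[{\cite[Propositions 2.2.7 and 2.3.5, Theorem 2.5.1, \S2.6]{How06}}]\label{Howard}
Suppose that a nonzero bipartite Euler system is given. Then $\Sel_m\simeq\bar R\oplus M_m^2$ for even $m$, and $\Sel_m\simeq M_m^2$ for odd $m$. If the system is free and $\delta$ is the least valuation of a $\lambda_m$, then
\[
\bar R\lambda_m=\pi^{\delta+\len M_m}\bar R,\qquad \bar R\kappa_m=\pi^{\delta+\len M_m}\Sel_m.
\]
\end{theorem}

\section{The Euler systems of Heegner points}\label{s:heeg}

\subsection{Finite level systems}
In this subsection $f$ may be any weight two newform of level $M_0N^-$, where $M_0$ is a product of split primes different from $p$. We require its residual representation to be a twist of $\rb$ by a character of order at most two, unramified at $pN^-$. Let $\cS_m$ be the Shimura curve (for even $m$) or Shimura set (for odd $m$) of discriminant $N^-m$ and level $M_0$. For even $m$ let $J_m$ be its Jacobian. We map points to $J_m\otimes\Z_p$ using a Hecke operator that kills degrees and is a unit at $f$. All CM points have a fixed orientation at $M_0$ and conductor prime to $M_0N^-m$.

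\begin{theorem}[Bertolini--Darmon]\label{rec}
Let $m$ be a square-free product of $I$-admissible primes. There is a surjection
\[
T_pJ_m\otimes\cO\to T/I\quad(m\text{ even}),\qquad\phi_m\colon\cO[\cS_m]\to\cO/I\quad(m\text{ odd}),
\]
unique up to a unit, on which the Hecke operators away from $m$ act as on $f$, and $U_\ell$ acts by $\epsilon_\ell$ for $\ell\mid m$. The first map is Galois equivariant; let $z_m(x)$ be the resulting Kummer class of a CM point $x$. Let $\ell\nmid m$ be $I$-admissible, and match CM points by reduction modulo $\ell$. Then, up to units independent of $x$,
\[
\loc_\ell z_m(x)=\phi_{m\ell}(x)\ \text{ in }H^1_\ur\quad(m\text{ even}),\qquad
\loc_\ell z_{m\ell}(x)=\phi_m(x)\ \text{ in }H^1_{\ord}\quad(m\text{ odd}).
\]
\end{theorem}
\begin{proof}
This is \cite[Theorems 4.1, 4.2, 5.15 and 9.3]{BD}; see also \cite{PW,Zha}. We recall the argument to show that it needs nothing about $a_p$, the splitting of $p$, or the ramification of $\rb$ at $M_0$.

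Localize at the maximal ideal of the full Hecke algebra given by $f$. At each prime dividing $N^-m$, the residual representation is ramified or has non-scalar Frobenius, by \eqref{CR}. By Helm's theorem \cite[Lemma 6.5, Corollary 8.11, Remark 8.12]{Hel}, $T_pJ_m$ is then free of rank two over the Hecke algebra, and $\Z_p[\cS_m]$ is free of rank one for odd $m$. This gives uniqueness, and reduces existence to that of a character of the Hecke algebra with values in $\cO/I$.

We induct on $m$. If $m$ is even, $\cS_{m\ell}$ is the supersingular locus of $\cS_m$ modulo $\ell$. By Ihara's lemma its Kummer map to $H^1_\ur(K_\ell,T/I)$ is surjective \cite[\S9]{BD}. This gives $\phi_{m\ell}$ and the first formula. If $m$ is odd, the \v Cerednik--Drinfeld uniformization identifies the localized component group of $J_{m\ell}$ at $\ell$ with $\cO[\cS_m]/(T_\ell-\epsilon_\ell(\ell+1))$, compatibly with the specialization of CM points \cite[\S\S5, 8]{BD}. This gives the character at level $m\ell$ and the second formula. Both arguments take place at $\ell$.
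\end{proof}

\subsection{Iwasawa theoretic systems}
Return to the forms $f$ of \S\ref{ss:gen}. Let $P[p^n]$ be a compatible sequence of CM points of conductor $p^n$ on $\cS_m$, and put $\Delta=\Gal(K[p^\infty]/K_\infty)$. By the Hecke relations, the divisors $\sum_{\delta\in\Delta}\delta P[p^n]$ give norm systems. For $m\in\cN_k$ their limits are
\[
\kappa_m\in H^1(K,\T/p^k)\quad(m\text{ even}),\qquad\lambda_m\in\Lambda/p^k\quad(m\text{ odd}).
\]
By Theorem \ref{rec} they satisfy the reciprocity laws up to units of $\Lambda$. For $m=1$ we obtain $\kappa\in H^1(K,\T)$. This module is torsion-free by \eqref{surj}. Moreover $\kappa\ne0$: for all large $n$, the point $P[p^n]$ has a nonzero component at a character of $\Gamma$ of conductor $p^n$ \cite[Theorems 1.5 and 1.10]{CV07}.

Let $\cP_m$ be the sum of $\phi_m$ over the conjugates of $P[1]$, and let $\one\colon\Lambda\to\cO$ be the augmentation. The trace of $P[p]$ to $K$ is $a_p-1-\chi_K(p)$ times that of $P[1]$. It follows that, up to units,
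\begin{equation}\label{bottom}
\one(\kappa)=e_py_K,\qquad\one(\lambda_m)=e_p\cP_m,
\end{equation}
where $e_p=(1-\alpha^{-1})(1-\chi_K(p)\alpha^{-1})$ if $p$ is ordinary, and $e_p=1$ if $p$ is supersingular. This is where we use the restriction on $\epsilon$.

\begin{lemma}\label{conditions}
There is $t$ such that, for every $k$, every even $m\in\cN_{k+t}$ and every $w\mid Np$, the class $\loc_w\kappa_m\bmod p^k$ lies in the image of $\cF_w$. In particular $\kappa\in H^1_\cF(K,\T)$.
\end{lemma}
\begin{proof}
Let $w\mid N$. The obstruction to lifting a class from $\T/p^{k+t}$ to $\T$ lies in $H^2(K_w,\T)[p^\infty]$, and reduction to $\T/p^k$ multiplies it by $p^t$. So any $t$ that kills this module will do.

By Raynaud's theorem, the maps of Theorem \ref{rec} extend to finite flat group schemes over $\Z_p$. So the classes $z_m(x)$ are flat above $p$. If $p$ is supersingular, flat classes are Kummer classes for $E$, and Proposition \ref{local} applies. If $p$ is ordinary, flat classes become unramified in $T^-/p^{k+t}$. A norm-compatible family of unramified classes is zero, as the tower is eventually totally ramified. Hence $\loc_p\kappa_m$ comes from $\T^+/p^{k+t}$, and we argue as at $w\mid N$.
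\end{proof}

Let $s\colon\Lambda\to R$ be a continuous $\cO$-algebra map to the integers of a finite extension of $\Frac\cO$. Put $T_s=\T\otimes_sR$, $V_s=T_s[1/p]$ and $A_s=V_s/T_s$. Call $s$ \emph{regular} if $s(\kappa)\neq0$ and $H^0(K_w,V_s)=0$ for all $w\mid N^+$. This excludes finitely many kernels. For regular $s$, let $\cF_{s,w}$ be the finite group $H^1(K_w,T_s)$ if $w\mid N$, and let $\cF_{s,p}$ be the saturation of the $R$-span of the image of $L$. Together with the unramified conditions elsewhere, these induce cartesian self-dual Selmer structures on the quotients of $T_s$. Define
\[
\delta(s)=\lim_{k\to\infty}\ \min_{m\in\cN_k\text{ odd}}\len R/(p^k,s(\lambda_m)).
\]

\begin{proposition}\label{dvr}
If $s$ is regular, then $\Sel(T_s)\simeq R$ and $\Sel(A_s)\simeq(\Frac R/R)\oplus M_s^2$, where
\[
\len M_s=\ind s(\kappa)-\delta(s),\qquad\ind s(\kappa)=\len\Sel(T_s)/Rs(\kappa).
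\]
\end{proposition}
\begin{proof}
Take $k$ large and $k'\ge2k+t$. By Lemma \ref{conditions}, the elements indexed by $\cN_{k'}$ give a nonzero bipartite Euler system for $T_s/p^k$. It lifts modulo $p^{2k}$, so it is free \cite[Lemma 3.3.6]{How06}. We have $\Sel_1=\Sel(A_s)[p^k]$. Apply Theorem \ref{Howard} at $m=1$ and let $k$ grow, as in \cite[Proposition 3.3.3]{How06}.
\end{proof}

\subsection{Reduction modulo $p$}\label{ss:modp}
For $m\in\cN$, choose a newform $f_m$ of level $N_0N^-m$ with residual representation $\rb$ \cite{DT}. Let $\eta$ be a character of order at most two, unramified at $Nm$. Define $\Sel_m(\eta)\subset H^1(\Q,\rb\otimes\eta)$ by the images of the Bloch--Kato conditions for $f_m\otimes\eta$.

These conditions are self-dual. Over the field cut out by $\eta$, they are flat above $p$, they are the image of the cohomology of the Tate line at primes dividing $N^-m$, and they are unramified elsewhere. At $q\mid N_0$ this holds because the level is minimal, so that the inertia invariants of the divisible module are divisible. The Tate line is determined by $\rb$, by \eqref{CR}. So away from $m$ the conditions do not depend on $m$.

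Let $\ell\nmid m$ be admissible. If $\eta(\ell)\ne\epsilon_\ell$, then $H^1(\Q_\ell,\rb\otimes\eta)=0$. If $\eta(\ell)=\epsilon_\ell$, this group is a plane, and global duality gives
\begin{equation}\label{pm}
\dim\Sel_{m\ell}(\eta)=\dim\Sel_m(\eta)+\begin{cases}-1&\text{if }\loc_\ell\Sel_m(\eta)\neq0,\\+1&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{deep}
If $\rb$ is primitive over $K$, then for every $k$ there is an odd $m\in\cN_k$ with $\bar\cP_m\neq0$.
\end{lemma}
\begin{proof}
The traces to $K$ of the points of conductor one, at level $N_0$, give a nonzero bipartite Euler system over $\F$ with Selmer groups $\Sel_m(1)\oplus\Sel_m(\chi_K)$. By Lemma \ref{cheb} and \eqref{pm}, this group vanishes for some $m\in\cN_k$. By Theorem \ref{Howard}, $m$ is odd and $\bar\cP_m\ne0$.
\end{proof}

We will use the following form of Ihara's lemma. A mod $p$ automorphic function on a definite quaternion algebra that is invariant under $\mathrm{SL}_2(\Q_q)$, for a prime $q$ where the algebra splits, factors through the reduced norm. This follows from strong approximation. Such a function cannot be a nonzero eigenfunction for a twist of $\rb$.

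Let $\bar\lambda_m\in\F[[\Gamma]]$ be the limit attached to the mod $\varpi$ eigenfunction $\bar\phi_m$ of level $N_0$. For $q\mid Q$, let $\gamma_q\in\Gamma$ be the Frobenius element of a prime above $q$. It has infinite order, because $q$ splits.

\begin{lemma}\label{lower}
For $f=f_E$ and odd $m\in\cN_k$, we have $\lambda_m\equiv\bar\lambda_m\prod_{q\mid Q}(\gamma_q-a_q)\bmod\varpi$, up to a unit.
\end{lemma}
\begin{proof}
Add the primes $q\mid Q$ one at a time. Let $d_0,d_1$ be the two degeneracy maps at $q$. Since $T_q$ acts on $\bar\phi_m$ by $a_q(1+q)$ and $a_q=\pm1$, the function $\bar\phi_m\circ d_1-a_q\bar\phi_m\circ d_0$ has $U_q$-eigenvalue $a_q$. It is nonzero by Ihara's lemma. By uniqueness we arrive at $\phi_m\bmod\varpi$. On CM points, $d_0$ and $d_1$ differ by the action of a prime above $q$.
\end{proof}

\section{Control theorem}\label{s:control}

\subsection{The error term}
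If $f=f_E$ and $q\mid Q$, let $n_q$ be the valuation at $q$ of the minimal discriminant, so that $p\mid n_q$, and put
\[
\tau_q(s)=\len R/(n_q,\,s(\gamma_q)-a_q).
\]
If $f=f_0$, put $\tau_q=0$. Put $\tau_p=0$ if $p$ is supersingular, and otherwise
\[
\tau_p(s)=\len H^2(K_p,T_s^+)+\len\ker\bigl(H^1(K_p,T_s^-)_\tor\to H^2(K_p,T_s^+)\bigr).
\]

\begin{lemma}\label{taup}
Let $p$ be ordinary. There is an ideal $\mathfrak b\subset\Lambda$ of finite index with the following property: if $\pi^n\in s(\mathfrak b)R$, then $\tau_p(s)\le4n$, and $\tau_p(s)$ depends only on the filtered Galois module $T_s/\pi^{2n}$. Also $\tau_p(\one)=2\len\cO/e_p$.
\end{lemma}
\begin{proof}
The residue fields of $K_\infty$ above $p$ are finite, and $\alpha$ is not a root of unity. So $H^2(K_p,\T^+)$ and $H^0(K_p,\T^-\otimes\Lambda^\vee)$ are finite. Hence some ideal $\mathfrak b$ of finite index kills $H^2(K_p,T_s^+)$ and $H^1(K_p,T_s^-)_\tor=H^0(K_p,A_s^-)$ for all $s$. Each of these groups has at most two generators. The map between them is a Bockstein map for $T_s^-/\pi^{2n}$ followed by a connecting map for $T_s/\pi^n$. This proves the first assertion. For $s=\one$ both groups have the length of $\cO/e_p$. The map is then zero, because the points of an ordinary $p$-divisible group surject onto those of its \'etale quotient.
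\end{proof}

\begin{theorem}\label{control}
The modules $H^1_\cF(K,\T)$ and $X$ have rank one. Let $c\in\Frac\Lambda$ generate the fractional ideal $\Char(H^1_\cF(K,\T)/\Lambda\kappa)^2\Char(X_\tor)^{-1}$. For every regular $s$,
\begin{equation}\label{error}
\ord_Rs(c)=2\delta(s)-\tau_p(s)-2\sum_{q\mid Q}\tau_q(s).
\end{equation}
\end{theorem}
\begin{proof}
Let $C$ be the Selmer complex \cite{Nek} of $\T$, unramified outside $Np$, whose local condition at $w\mid Np$ consists of the $0$-cochains and the $1$-cocycles with class in $\cF_w$. This local complex is quasi-isomorphic to $\cF_w[-1]$. The complex $C$ is perfect since $\Lambda$ is regular. By Poitou--Tate duality its only cohomology groups are $H^1(C)=H^1_\cF(K,\T)$ and $H^2(C)=X$.

Define $C_s$ over $R$ in the same way from $\cF_s$. There is a natural map $C\otimes^{\mathbf L}R\to C_s$. Its cone is the sum over $w$ of the cones of
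\begin{equation}\label{cones}
\cF_w\otimes^{\mathbf L}R\to\cF_{s,w},
\end{equation}
shifted by $[-1]$. We compute the Euler characteristics of the cones of \eqref{cones}, in terms of $R$-lengths.

If $w\mid N^-$, then $w$ splits completely in $K_\infty$, and \eqref{cones} is an isomorphism. It is also an isomorphism at a supersingular $p$, by Proposition \ref{local}.

Let $w\mid q\mid N^+$, with inertia group $I_w$. Frobenius has infinite order in $\Gamma$, so it has no invariants on $H^1(I_w,\T)$, and $\cF_w=\T^{I_w}/(\mathrm{Fr}-1)$. Thus $\cF_w\otimes^{\mathbf L}R=H^1_\ur(K_w,T_s)$, and the cone is $(H^1(I_w,T_s)_\tor)^{\mathrm{Fr}=1}$. Now $H^1(I_w,T)_\tor$ vanishes unless $f=f_E$ and $q\mid Q$. In that case it is $\cO/n_q$, with Frobenius acting by $a_q$. So each of the two primes above $q$ contributes $\tau_q(s)$.

Let $p$ be ordinary. The finite module $H^2(K_p,\T^+)$ has derived base change of Euler characteristic zero. So the map $L\otimes^{\mathbf L}R\to H^1(K_p,T_s^+)$ contributes $\len H^2(K_p,T_s^+)$. The inclusion of $H^1(K_p,T_s^+)$ in its saturation $\cF_{s,p}$ contributes the second term of $\tau_p(s)$.

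In particular $C\otimes^{\mathbf L}R\to C_s$ is an isomorphism after inverting $p$. Applying Proposition \ref{dvr} to infinitely many $s$, we see that $H^1(C)$ and $H^2(C)$ have rank one. It follows that their localizations at the kernel of any regular $s$ are free.

The local conditions are isotropic, so cup product gives a pairing $H^1(C)\times H^2(C)\to\Lambda$. It is compatible with the corresponding pairing for $C_s$. The local conditions are exact orthogonal complements over $R$, and over each localization of $\Lambda$ at a height one prime. Over these rings the pairing therefore identifies $H^1$ with the dual of $H^2$. So we may regard $z=\kappa\otimes\kappa$ as an element of $\det^{-1}C\otimes\Frac\Lambda$. Localizing at height one primes shows that $\Lambda z=c\cdot\det^{-1}C$.

Consequently the image of $z$ has valuation $\ord_Rs(c)$ with respect to the lattice $\det^{-1}(C\otimes^{\mathbf L}R)$. With respect to $\det^{-1}C_s$ its valuation is
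\[
2\ind s(\kappa)-\len H^2(C_s)_\tor=2\delta(s),
\]
by Proposition \ref{dvr}. The second valuation exceeds the first by the sum of the Euler characteristics computed above.
\end{proof}

\subsection{Theorems A and C}
For each height one prime $\mathfrak P$ of $\Lambda$ we use a sequence of specializations $s_j$. If $\mathfrak P\ne(\varpi)$ has a root $x$, let $s_j(Y)=x+p^j$. If $\mathfrak P=(\varpi)$, let $s_j$ be the map to $\Lambda/(Y^j+\varpi)$. For large $j$ these are regular, and for $g\in(\Frac\Lambda)^\times$ we have
\[
\ord_Rs_j(g)=aj\ord_{\mathfrak P}(g)+O(1),
\]
with a constant $a>0$. An ideal of finite index in $\Lambda$ has image of bounded colength along the sequence. So $\tau_p(s_j)$ and $\tau_q(s_j)$ are bounded, as is the cohomology of the cones of \eqref{cones}.

\begin{proof}[Proof of Theorem \ref{A}]
Since $\delta\ge0$, \eqref{error} shows that $\ord_{\mathfrak P}c\ge0$ for every $\mathfrak P$. Thus $c\in\Lambda$. The map $X\otimes_{s_j}R\to H^2(C_{s_j})\simeq R\oplus M_{s_j}^2$ has kernel and cokernel of bounded length. Letting $j\to\infty$ shows that the elementary divisors of $X$ at $\mathfrak P$ occur in pairs, as in \cite[Theorem 2.2.10]{How04a}. This proves (2) and the divisibility. Complex conjugation preserves the local conditions and inverts $\Gamma$, which gives (1).

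It remains to decide when $c$ is a unit. This can be tested at any one $s$. Take the sequence $s_j$ for $\mathfrak P=(\varpi)$, and put
\[
\bar\delta=\lim_{k}\min_{m\in\cN_k\text{ odd}}\ord_Y\bar\lambda_m,\qquad e=\sum_{q\mid Q}\ord_Y(\gamma_q-a_q\bmod\varpi).
\]
For $f=f_E$ and large $j$ we have $\sum_q\tau_q(s_j)=e$. By Lemma \ref{lower}, $\min(\delta(s_j),j)=\min(e+\bar\delta,j)$. By Lemma \ref{taup}, $\tau_p(s_j)$ is eventually a constant $\bar\tau$ that depends only on $\rb$. Hence \eqref{error} shows that
\[
c(f_E)\text{ is a unit}\iff2\bar\delta=\bar\tau.
\]
If $p$ is supersingular, then $\bar\tau=0$. By \eqref{bottom} and Lemma \ref{deep}, $\bar\delta=0$ exactly when $\rb$ is primitive.

If $p$ is ordinary, the same argument shows that $c(f_0)$ is a unit if and only if $2\bar\delta=\bar\tau$. So we may replace $f_E$ by $f_0$. Now use the sequence $s_j(Y)=p^j$. For large $j$, Lemma \ref{taup} and \eqref{error} give
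\[
\ord_\cO s_j(c(f_0))=2\delta(s_j)-2\ord_\cO e_p.
\]
By \eqref{bottom}, this vanishes exactly when for every $k$ there is an odd $m\in\cN_k$ with $\cP_m$ a unit. By Lemma \ref{deep} this is primitivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $f=f_E$. The map $s=\one$ is regular by \eqref{bottom}, and $\cF_{\one}$ is the Kummer structure. The $p$-parts of the $c_q$ give the terms $\tau_q(\one)$. By \eqref{error}, Proposition \ref{dvr} and Lemma \ref{taup}, $\ord_p\one(c)$ is the right side of the stated identity minus the left side.
\end{proof}

\section{The BDP $p$-adic $L$-function}\label{s:BDP}

From now on $E$ is semistable, and we enlarge $\cO$ when necessary.

\subsection{An auxiliary field}
By Dirichlet's theorem there is a prime $r\equiv3\bmod4$, with $r\nmid3pND$, such that in $K'=\Q(\sqrt{-r})$ the primes dividing $N^-$ are inert and all other primes dividing $2pND$ split. Write $\chi=\chi_K$ and $\chi'=\chi_{K'}$. In this section, admissible primes are taken to be inert in both $K$ and $K'$.

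\begin{lemma}\label{kill}
There is an odd $m$ with $\Sel_m(\eta)=0$ for all four characters $\eta\in\{1,\chi,\chi',\chi\chi'\}$.
\end{lemma}
\begin{proof}
By the $p$-parity theorem \cite{DD} and \eqref{surj}, the parity of the dimension of the $p$-Selmer group of $E\otimes\eta$ is given by the root number. That root number is $\eta(-N)=\eta(-1)$ times the root number of $E$. The conditions defining $\Sel_1(\eta)$ differ from those of $E\otimes\eta$ only at $q\mid Q$, where all four characters are trivial. So the parity changes by the same amount for all four \cite[Theorem 1.4]{MR}. Thus $\dim\Sel_1(\eta)$ has one parity for the two even characters, and the other parity for the two odd characters.

An admissible prime $\ell$ affects only the pair with $\eta(-1)=\epsilon_\ell$. By Lemma \ref{cheb} and \eqref{pm}, we can choose $\ell$ so that the nonzero dimensions in a given pair drop by one, while a zero dimension becomes one. The two dimensions have the same parity, so their maximum drops. Repeating this, we kill both pairs. Exactly one pair requires an odd number of primes.
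\end{proof}

Fix such an $m$, and put $g=f_m$. Let $\phi$ be its eigenfunction on the Shimura set of level $N_0$ and discriminant $N^-m$. We take $\phi$ with values in the Hecke field, integral at $\varpi$ and nonzero modulo $\varpi$. Let $F$ be $K$ or $K'$, and let $\eta$ be trivial or the quadratic character of the other field, of conductor $c_\eta$. Then $\eta|_{G_F}$ is a ring class character of conductor $c_\eta$. Put
\[
\cP(F,\eta)=\sum_{\sigma\in\Gal(F[c_\eta]/F)}\eta(\sigma)\phi(\sigma P[c_\eta])\in\cO.
\]
Thus $\cP(K,1)$ reduces to $\bar\cP_m$.

\begin{lemma}\label{transfer}
We have $\cP(K,1)\cP(K,\chi')=\pm\cP(K',1)\cP(K',\chi)$.
\end{lemma}
\begin{proof}
The explicit Gross--Waldspurger formula \cite[Theorem 1.2]{CST} reads
\[
L(g\otimes\eta,1)L(g\otimes\eta\chi_F,1)=\frac{8\pi^2(g,g)}{\langle\phi,\phi\rangle}\cdot\frac{\cP(F,\eta)^2}{c_\eta\sqrt{|D_F|}}.
\]
Multiply the two formulas for $K$, and the two formulas for $K'$. In each case the left side is the product of the four twisted central values, and the denominators multiply to $r|D|$.
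\end{proof}

\begin{proposition}[Zhang]\label{Zhang}
If $p$ is ordinary and unramified in $F\in\{K,K'\}$, then $\cP(F,1)$ is a unit.
\end{proposition}
\begin{proof}
The level of $g$ is square-free, $\rb$ is ramified at every prime dividing $N_0$, and \eqref{CR} holds. By Ribet's theorem, $\rb$ is ramified at some prime other than $p$. The Selmer group of $g$ over $F$ is zero. The assertion now follows from the rank zero formula and the period comparison of \cite[Theorems 7.1 and 6.4]{Zha}, as in the proof of \cite[Theorem 7.2]{Zha}.
\end{proof}

The remaining cases are covered by the next theorem, whose proof occupies \S\S\ref{ss:rank1}--\ref{ss:eis}.

\begin{theorem}\label{branch}
Let $\eta\in\{1,\chi\}$. If $p$ is supersingular or $p\mid c_\eta$, then $\cP(K',\eta)$ is a unit.
\end{theorem}

\subsection{Passage to rank one}\label{ss:rank1}
Put $\bar V=\rb\otimes\eta$. The hypothesis of Theorem \ref{branch} ensures that $\bar V$ has no invariants under any subgroup of $p$-power index in the inertia group at $p$. In particular $H^1(\Q_p,\bar V)$ has dimension two. In the rest of this section $\Gamma$, $\Delta$ and $\Lambda$ refer to $K'$, and $p=v\bar v$ in $K'$.

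Write $\eta=\eta_0\psi$, where $\eta_0$ has conductor $D_0$ prime to $p$, and $\psi$ has conductor $c_\psi\in\{1,p\}$. Identify the quaternion algebra with a matrix algebra at the primes dividing $D_0$, so that $K'$ is diagonal. With $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ at those primes, put
\[
\phi_1(x)=\eta_0(\operatorname{Nrd}x)\sum_{a\in(\Z/D_0)^\times}\eta_0(a)\,\phi(x\,n(a/D_0)).
\]
This is an eigenfunction of level $M_0=N_0D_0^2$ for $g\otimes\eta_0$.

It is nonzero modulo $\varpi$. To see this, twist by one prime $q\mid D_0$ at a time, and expand in characters of the unipotent group. The twist multiplies the components at primitive characters by Gauss sums, which are units, and kills the others. If the twist vanished, the function would be invariant under $n(1/q)$ and $\mathrm{SL}_2(\Z_q)$, hence under $\mathrm{SL}_2(\Q_q)$. This contradicts Ihara's lemma.

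Right translation by the $n(a/D_0)$ turns the CM points of conductor $c_\psi$ into those of conductor $c_\eta$. Hence
\begin{equation}\label{twist}
\cP(K',\eta)=\pm\sum_{\sigma\in\Gal(K'[c_\psi]/K')}\psi(\sigma)\phi_1(\sigma P[c_\psi]).
\end{equation}

Relax the condition at $p$ in $\Sel_m(\eta)$ and in $\Sel_m(\eta\chi')$. By global duality we get lines, spanned by classes $b$ and $b'$ that do not satisfy the condition at $p$. By Lemma \ref{cheb}, choose an admissible $\ell$ with $\epsilon_\ell=\eta(-1)$ and $\loc_\ell b\neq0$. Then $\Sel_{m\ell}(\eta\chi')=0$, and $\Sel_{m\ell}(\eta)$ is spanned by a class $b_1$ that is ramified at $\ell$. Global reciprocity for $b$ and $b_1$ shows that $\loc_pb_1\neq0$. So the Selmer group over $K'$ at level $m\ell$, relaxed above $p$, is spanned by $b_1$ and $b'$. It injects into both $H^1(K'_v,\bar V)$ and $H^1(K'_{\bar v},\bar V)$.

Put $h=f_{m\ell}$, and let $A$ be the divisible Galois module of $h\otimes\eta$.

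\begin{lemma}\label{Gr}
A class in $H^1(K'_\infty,A)$ that is locally trivial away from $\bar v$ is zero. The same holds with $v$ in place of $\bar v$.
\end{lemma}
\begin{proof}
It suffices to treat classes killed by the maximal ideal of $\Lambda$. These come from $H^1(K',\bar V)$. Such a class is trivial at $v$, since $\bar V$ has no local invariants there. A nonsplit prime splits completely in $K'_\infty$, so there the class satisfies the Bloch--Kato condition. At a split prime $w\nmid p$ it is unramified, since $A^{I_w}$ is divisible. It is therefore zero by the injectivity just proved.
\end{proof}

\subsection{BDP formulas}
Let $h_1=h\otimes\eta_0$ and $a_p=a_p(h_1)$. Let $\cS$ be the Shimura curve of discriminant $N^-m\ell$ and level $M_0$. The $h_1$-quotient of the Tate module of its Jacobian is the Tate module of a $p$-divisible group $\cG$ over $\Z_p$ with an action of $\cO$. Fix a basis of the Lie algebra of $\cG$ over $\cO$. We write $\log$ for the logarithm of $\cG$, and for its composite with the map from points of $\cS$ to $\cG$.

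Let $W=W(\bar\F_p)$, with Frobenius $\sigma$. Let $\varphi$ act on power series in $t-1$ over $(\cO\otimes W)[1/p]$ by $1\otimes\sigma$ and $t\mapsto t^p$. By the Eichler--Shimura relation, the formal group $\hat\cG$ has Honda type $p-a_p\varphi+\varphi^2$. Honda's theory (\cite[\S2]{Hon}, \cite[\S10.2]{Haz}) gives:
\begin{itemize}
\item[(H)] A series $\Xi$ with $\Xi(1)=0$ and integral derivative is the logarithm of a point of $\hat\cG(W[[t-1]])$ vanishing at $t=1$ if and only if $(p-a_p\varphi+\varphi^2)\Xi\equiv0\bmod p$.
\end{itemize}

We recall the construction of the $p$-adic $L$-function of \cite{BDP} by Serre--Tate expansions, following \cite[\S3]{CH} and \cite{Bro}. The group $G=\Gal(K'[p^\infty]/K')=\Delta\times\Gamma$ contains $\Z_p^\times$ as its inertia group at $v$. It acts simply transitively on the pairs formed by a CM point of conductor one (with fixed orientation) and a Serre--Tate coordinate $t$ on its residue disc. Write $x_\gamma(t)$, for $\gamma\in G$, for the resulting parametrized discs. Then $x_{u\gamma}(t)=x_\gamma(t^u)$ for $u\in\Z_p^\times$. If $\zeta$ has order $p^n$, then $x_\gamma(\zeta)$ is the $\gamma$-conjugate of a fixed CM point of conductor $p^n$.

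Put $\Xi_\gamma(t)=\log x_\gamma(t)$. The quotient by the canonical subgroup is a lift of Frobenius, given by $t\mapsto t^p$. So the eigenvalue equation for $T_p$ gives
\[
\Xi_\gamma^\flat(t):=\Xi_\gamma(t)-\frac1p\sum_{\zeta^p=1}\Xi_\gamma(\zeta t)=\frac1p(p-a_p\varphi+\varphi^2)\Xi_\gamma(t).
\]
This series is integral, by (H) and because $p\mid\Xi_\gamma(1)$. It is thus the Amice transform of a measure on $\Z_p^\times$. These measures fit together into a measure on $G$. Multiplying by $\psi$ and projecting to $\Gamma$, we obtain $\sL\in(\cO\otimes W)[[\Gamma]]$. Frobenius multiplies $\sL$ by an element of $\pm\Gamma$. So its components in the factors of $\cO\otimes W$ have the same Iwasawa invariants, and we may work with any one of them.

Let $P=\sum_{\gamma\in\Gal(K'[c_\psi]/K')}\psi(\gamma)\gamma P[c_\psi]$. Directly from the definition,
\begin{equation}\label{value}
\sL(\one)=\frac{1-a_p+p}{p}\log P\quad(\psi=1),\qquad\sL(\one)=\pm\frac{\log P}{\mathfrak g(\psi)}\quad(\psi\neq1),
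\end{equation}
where $\mathfrak g(\psi)$ is the quadratic Gauss sum.

Let $\xi$ be an unramified anticyclotomic Hecke character of $K'$ of type $(j,-j)$, with $j\ge1$, whose $p$-adic avatar is $\psi\hat\xi$ for a character $\hat\xi$ of $\Gamma$. Identify $\mathbb C$ with $\mathbb C_p$. Waldspurger's formula gives
\begin{equation}\label{interp}
\sL(\hat\xi)^2=C\,B^j\,\xi(\mathfrak M)\cdot(j-1)!\,j!\;\mathcal E(\xi)^2L(h_1/K',\xi,1);
\end{equation}
see \cite[\S8]{Bro} for square-free level and \cite[Theorem 3.2.10]{LZZ} in general. Here $\mathcal E(\xi)$ is the inverse of the local $L$-factor at one prime above $p$, and $\mathfrak M$ is an ideal of norm $M_0$. The nonzero constants $B$ and $C$ include the periods and do not depend on $\xi$. Their values will not matter.

\begin{proposition}\label{mu}
We have $\sL\not\equiv0\bmod\varpi$.
\end{proposition}
\begin{proof}
Suppose that $\sL\equiv0$. Fix $\gamma\in G$, and put
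\[
\Xi(t)=\sum_{\delta\in\Delta}\psi(\delta)\bigl(\Xi_{\delta\gamma}(t)-\Xi_{\delta\gamma}(1)\bigr).
\]
This is the logarithm of a point $\Phi\in\hat\cG(W[[t-1]])$, and $(p-a_p\varphi+\varphi^2)\Xi\equiv0\bmod p\varpi$.

Let $\theta=t\,d/dt$. Since $\theta\varphi=p\varphi\theta$, we get $\theta\Xi\equiv a_p\varphi(\theta\Xi)\bmod\varpi$. For $u\in\mu_{p-1}\subset\Delta$ we have $\Xi(t^u)=\psi(u)\Xi(t)$. As $p\ge5$, we can take $u\ne\pm1$, and this forces $\theta\Xi(1)=0$. Modulo $\varpi$, the operator $\varphi$ multiplies the order of vanishing at $t=1$ by $p$. Therefore $\theta\Xi\equiv0\bmod\varpi$. Now (H) applies to $\Xi/\varpi$, and shows that $\Phi$ is divisible by $\varpi$.

Let $y_n=\sum_{\delta\in\Delta}\psi(\delta)\delta P[p^n]$, and let $u\in1+p\Z_p\subset G$. Let $z\in H^1(K'^{(n)},\bar V)$ be the Kummer class of $uy_n-y_n$. For $\zeta$ of order $p^n$, the points $\Phi(\zeta^u)-\Phi(\zeta)$ run through the conjugates of $uy_n-y_n$ as $\gamma$ varies. So at each place above $v$, the class $z$ dies over $W[\zeta][1/p]$. This field has degree prime to $p$ over the completed maximal unramified extension of the local field, and $\bar V$ has no inertia invariants. Hence $z$ is trivial above $v$. At places away from $p$, Kummer classes die in the cohomology of $A$. By Lemma \ref{Gr} and \eqref{surj}, $z=0$.

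Apply Theorem \ref{rec} over $K'$ at the prime $\ell$. We find that for every $n$ the function
\begin{equation}\label{theta}
u\longmapsto\sum_{\delta\in\Delta}\psi(\delta)\phi_1(\delta uP[p^n])\bmod\varpi
\end{equation}
is constant on the open subgroup $1+p\Z_p$ of $G$. We show that this is false.

An ideal prime to $p$ whose Artin symbol lies in $\Delta$ has a power generated by a rational number, so it equals its conjugate. The only such symbols are therefore $1$ and the symbol $\sigma_r$ of $(\sqrt{-r})$, which has order two. The pair $(x,\sigma_rx)$ is a CM point on the Shimura set $\cS'$ of level $M_0r$. So \eqref{theta} is a sum over representatives $\delta$ of $\Delta/\langle\sigma_r\rangle$ of values of the function $\phi'=\phi_1\circ d_0+\psi(\sigma_r)\phi_1\circ d_1$ on $\cS'$. Modulo $\varpi$ this function is nonzero by Ihara's lemma, and it is not constant since it is not Eisenstein. The representatives are distinct modulo Artin symbols of ideals prime to $p$. By the theorem of Cornut--Vatsal \cite[Corollary 2.10]{CV05}, for large $n$ the map $u\mapsto(\delta uP[p^n])_\delta$ sends $1+p\Z_p$ onto $(\cS')^{\Delta/\langle\sigma_r\rangle}$. Hence \eqref{theta} is not constant.
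\end{proof}

\subsection{The Eisenstein congruence divisibility}\label{ss:eis}
Let $X_2$ be the dual of the Selmer group of $A$ over the $\Z_p^2$-extension of $K'$, with no condition at one prime above $p$ and the unramified condition everywhere else. Let $\mathcal L_2$ be the two-variable Rankin--Selberg $p$-adic $L$-function of \cite[\S1]{CLW}. In the notation of that paper, the Hecke character is the restriction to $K'$ of $\eta$ times the Teichm\"uller character.

The function $\mathcal L_2$ is an Iwasawa function divided by finitely many Euler factors, none of which vanishes identically on the anticyclotomic line. On that line, its interpolation formula has the form \eqref{interp}, with other constants and without the factor $\xi(\mathfrak M)$.

\begin{theorem}[{Castella--Liu--Wan \cite[\S\S5.2, 8.2]{CLW}}]\label{CLW}
Suppose that $h$ has weight two and square-free level prime to $p$, and that its residual representation is irreducible over $K'$. Suppose that some prime dividing the level is nonsplit in $K'$, that $2$ splits in $K'$ or divides the level, and that $p$ and the primes dividing $c_\eta$ split in $K'$. Then
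\[
a\cdot\Char(X_2)\subset(\mathcal L_2)
\]
for some nonzero Iwasawa function $a$ of the cyclotomic variable alone.
\end{theorem}

All of these hypotheses hold for our $h$, $K'$ and $\eta$.

\begin{proposition}\label{unit}
The element $\sL$ is a unit.
\end{proposition}
\begin{proof}
Let $\mathcal L$ be the restriction of $\mathcal L_2$ to the anticyclotomic line. The characters allowed in \eqref{interp} include a progression $\xi_0\xi_1^i$, $i\ge0$, with $\hat\xi_1$ of infinite order. Here $\xi_0$ can be taken of type $(j,-j)$ with $j=p-1$ if $\psi=1$, and $j=(p-1)/2$ otherwise. Since $\sL\ne0$, we have $\mathcal L\neq0$. Comparing the interpolation formulas along the progression, we see that translation by $\hat\xi_1$ multiplies $\sL^2/\mathcal L$ by a constant. The divisor of this quotient on the open unit disc is finite and invariant under that translation, so it is empty. Thus $\mathcal L$ and $\sL^2$ differ by a unit after inverting $p$.

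Let $Z$ be the prime element in the cyclotomic variable that defines the anticyclotomic line. The dual of $X_2/ZX_2$ consists of classes over $K'_\infty$ that are unramified away from one prime above $p$. Such a class is trivial at the other prime above $p$, where there are no inertia invariants. It is trivial at the split primes $w\nmid p$, which are finitely decomposed and have $A^{I_w}$ divisible. At nonsplit primes the unramified classes are killed by a fixed power of $p$. By Lemma \ref{Gr}, $X_2/ZX_2$ is killed by a power of $p$. The characteristic ideal contains the Fitting ideal, so a generator $c_2$ of $\Char(X_2)$ divides a power of $p$ modulo $Z$.

By Theorem \ref{CLW}, $ac_2=a'\mathcal L_2$ with $a'$ integral. Both $c_2$ and $\mathcal L_2$ are units at the prime $(Z)$, so after cancelling we may assume that $Z\nmid a$. Reducing modulo $Z$, we see that $\sL$ has no zeros. By Proposition \ref{mu} it is a unit.
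\end{proof}

\begin{proof}[Proof of Theorem \ref{branch}]
Suppose that the Kummer class of $P$ in $H^1(K',\bar V)$ is zero. Let $F/\Q_p$ be the field cut out by $\psi$. Then $P=\varpi P'$ with $P'$ in the $\psi$-eigenspace of $\cG(\cO_F)$. This eigenspace lies in the formal group, because $\cG$ is connected or $\psi$ is ramified. The ramification index of $F$ is less than $p-1$, so $\log P'$ is divisible by a uniformizer of $F$. By \eqref{value}, $\varpi$ divides $\sL(\one)$. This contradicts Proposition \ref{unit}.

The Kummer class of $P$ is therefore a nonzero multiple of $b_1$, so it is ramified at $\ell$. By Theorem \ref{rec}, the right side of \eqref{twist} is nonzero modulo $\varpi$.
\end{proof}

\subsection{Theorem B}
\begin{proof}[Proof of Theorem \ref{B}]
If $p$ is ordinary and $p\nmid D$, then $\cP(K,1)$ is a unit by Proposition \ref{Zhang}. In all other cases $\cP(K',\chi)$ is a unit by Theorem \ref{branch}. So is $\cP(K',1)$, by Theorem \ref{branch} if $p$ is supersingular and by Proposition \ref{Zhang} if $p$ is ordinary. Since $\cP(K,1)$ and $\cP(K,\chi')$ are integral, Lemma \ref{transfer} shows that $\cP(K,1)$ is a unit. Thus $\bar\cP_m\neq0$, and Theorem \ref{A} applies.
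\end{proof}

\appendix
\section{Local points}

Let $p$ be supersingular. We work with coefficients in $\Z_p$ and identify $E(F)\hat\otimes\Z_p$ with the points of the formal group $\hat E$, for finite extensions $F/\Q_p$. The limit of a norm system $(d_n)$ of local points lies in $L$. Its image in $H^1(K_p,E[p])$ is the trace to $K_p$ of $d_0$ if $\epsilon=+$, and of $d_1$ if $\epsilon=-$. Call this trace the \emph{base} of the system.

\begin{proposition}\label{points}
The bases of norm systems of local points span the two-dimensional space $\hat E(K_p)/p$.
\end{proposition}

It suffices to construct systems supported at one place $w$ of $K_\infty$ above a given $v\mid p$.

\subsection{Split primes}
We follow Kobayashi \cite[\S8]{Kob}. By compactness it is enough to construct $d_0,\dots,d_{n_1}$ for each $n_1\ge1$. Choose a finite unramified extension $k/\Q_p$ with $K^{(n_1)}_w\subset k(\mu_{p^{n_1}})$, and $a\in\cO_k$ of trace $1$. Put
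\[
\Xi(t)=\sum_{i\ge1}(-1)^{i-1}p^i\sigma^{-2i}(a)+\sum_{i\ge0}(-p)^{-i}\sigma^{2i}(a)(t^{p^{2i}}-1).
\]
Then $(p+\varphi^2)\Xi=pat$, so $\Xi$ is the logarithm of a point $\Phi\in\hat E(\cO_k[[t-1]])$ by Honda's theory. Also $\sum_{\zeta^p=1}\Xi(\zeta t)=-\varphi^2\Xi(t)$.

Hence, for a compatible system of roots of unity, the points $e_n=(\sigma^{-n}\Phi)(\zeta_{p^n})$ satisfy $\Tr e_{n+1}=-e_{n-1}$ for $n\geq1$. The traces of $e_0$ and $e_1$ to $\Q_p$ have logarithms $p/(1+p)$ and $-2p/(1+p)$. Let $d_n$ be the sum of the translates of $e_n$ under $\Gal(k(\mu_{p^{n_1}})/K^{(n_1)}_w)$. For either sign the base generates $\hat E(\Q_p)$.

\subsection{Nonsplit primes}
Let $F=K_v\Q_{p^2}$, let $\cO_v$ be the integers of $K_v$, and let $\pi$ be a uniformizer of $K_v$. Choose a parametrization $\Pi\colon X_0(N)\to E$ with $\Pi(\infty)=0$ and Manin constant prime to $p$. This is possible by \eqref{surj} and \cite[Corollary 4.1]{Maz}.

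The form $f_E\bmod p$ does not vanish at all supersingular points. Otherwise it would be the Hasse invariant times a form of weight $3-p<0$. Choose a supersingular point where it does not vanish, and a model of that point over $\F_{p^2}$ with Frobenius $-p$. Then $\Pi$ maps its deformation disc over $\Z_{p^2}$ isomorphically onto a residue disc of $E$.

Let $\cO_B$ be the endomorphism ring of the formal group of this point. A normalized embedding $\cO_v\to\cO_B$ gives a canonical lift $x$ over $\cO_F$ \cite{Gro}. The formal group of $x$ is a Lubin--Tate group relative to $F/K_v$, with parameter $-p$ \cite[Chapter I]{dS}. Identify its Tate module with $\cO_v$. The lattices $\Z_p+p^n\cO_v$ define points $x_n$ of $X_0(N)$, with $x_0=x$. By Lubin--Tate theory, $x_n$ is rational over the class field of $K_v$ with group $K_v^\times/\Q_p^\times(\Z_p+p^n\cO_v)^\times$.

For $n\ge1$, the divisor $T_px_n$ is the sum of $x_{n-1}$ and the $p$ conjugates of $x_{n+1}$ over the field of $x_n$. If $v$ is ramified, $T_px_0$ is the sum of the $p$ conjugates of $x_1$ over $F$ and the point $x'$ given by the lattice $\pi\cO_v$. Note that $x''=x$.

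Since $a_p=0$, the group $\hat E$ is a Lubin--Tate group over $\Z_{p^2}$, so $\Z_{p^2}$ acts on it. For $b\in\Z_{p^2}$, let $d_n$ be the sum of the translates of $b\,\Pi(x_n)$ under the torsion subgroup of $K_v^\times/\Q_p^\times$. This is a norm system in the fields $K^{(n)}_w$. For $\epsilon=+$ its base is a unit multiple of $\Tr_{F/K_v}(b\,\Pi(x))$. If $v$ is ramified and $\epsilon=-$, we get the same base up to sign by starting from $x'$.

As $[F:K_v]\le2$, it remains to show that the points $\Pi(x)$, for all canonical lifts $x$, generate $\hat E(F)$ over $\Z_{p^2}$. The group $\cO_B^\times$ acts on the disc and permutes the canonical lifts. By Gross's theorem \cite[Proposition 3.3]{Gro}, the endomorphism ring of the formal group of $x$ modulo $\pi^n$ is $\cO_v+\pi^{n-1}\cO_B$. These orders decrease strictly. So for each $n\ge1$ some $u\in\cO_B^\times$ fixes $x$ modulo $\pi^n$ but not modulo $\pi^{n+1}$. The point $\Pi(ux)-\Pi(x)$ then has valuation exactly $n$ in $\hat E(F)$. Each graded piece of $\hat E(F)$ is a line over $\F_{p^2}$, so these points generate. This proves Proposition \ref{points}.\qed

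\begin{thebibliography}{BKNO}
\bibitem[BD05]{BD} M. Bertolini and H. Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).
\bibitem[BDP13]{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).
\bibitem[BLV]{BLV} M. Bertolini, M. Longo and R. Venerucci, \emph{The anticyclotomic main conjectures for elliptic curves}, arXiv:2306.17784.
\bibitem[Bro15]{Bro} E. H. Brooks, \emph{Shimura curves and special values of $p$-adic $L$-functions}, Int. Math. Res. Not. (2015).
\bibitem[Bur]{Bur} A. Burungale, \emph{On the non-triviality of the $p$-adic Abel--Jacobi image of generalised Heegner cycles modulo $p$, II: Shimura curves}, arXiv:1504.02342.
\bibitem[BBL]{BBL} A. Burungale, K. B\"uy\"ukboduk and A. Lei, \emph{Anticyclotomic Iwasawa theory of abelian varieties of $\mathrm{GL}_2$-type at non-ordinary primes II}, arXiv:2310.06813.
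\bibitem[BCK21]{BCK} A. Burungale, F. Castella and C.-H. Kim, \emph{A proof of Perrin-Riou's Heegner point main conjecture}, Algebra Number Theory 15 (2021).
\bibitem[BCS]{BCS} A. Burungale, F. Castella and C. Skinner, \emph{Base change and Iwasawa main conjectures for $\mathrm{GL}_2$}, arXiv:2405.00270.
\bibitem[BKNO]{BKNO} A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, \emph{Anticyclotomic Iwasawa theory of CM elliptic curves at ramified primes}, arXiv:2608.06879.
\bibitem[BKO21]{BKO} A. Burungale, S. Kobayashi and K. Ota, \emph{Rubin's conjecture on local units in the anticyclotomic tower at inert primes}, Ann. of Math. 194 (2021).
\bibitem[CST14]{CST} L. Cai, J. Shu and Y. Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory 8 (2014).
\bibitem[CH18]{CH} F. Castella and M.-L. Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. 370 (2018).
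\bibitem[CLW22]{CLW} F. Castella, Z. Liu and X. Wan, \emph{Iwasawa--Greenberg main conjecture for nonordinary modular forms and Eisenstein congruences on $\mathrm{GU}(3,1)$}, Forum Math. Sigma 10 (2022).
\bibitem[CS]{CS} F. Castella and T. Sano, \emph{On refined nonvanishing conjectures by Kurihara and Kolyvagin}, arXiv:2601.14504.
\bibitem[CW24]{CW} F. Castella and X. Wan, \emph{Perrin-Riou's main conjecture for elliptic curves at supersingular primes}, Math. Ann. 389 (2024).
\bibitem[CV05]{CV05} C. Cornut and V. Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. 10 (2005).
\bibitem[CV07]{CV07} C. Cornut and V. Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, in $L$-functions and Galois representations, Cambridge, 2007.
\bibitem[dS87]{dS} E. de Shalit, \emph{Iwasawa theory of elliptic curves with complex multiplication}, Academic Press, 1987.
\bibitem[DT94]{DT} F. Diamond and R. Taylor, \emph{Non-optimal levels of mod $l$ modular representations}, Invent. Math. 115 (1994).
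\bibitem[DD10]{DD} T. Dokchitser and V. Dokchitser, \emph{On the Birch--Swinnerton-Dyer quotients modulo squares}, Ann. of Math. 172 (2010).
\bibitem[GV00]{GV} R. Greenberg and V. Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. 142 (2000).
\bibitem[Gro86]{Gro} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986).
\bibitem[Haz78]{Haz} M. Hazewinkel, \emph{Formal groups and applications}, Academic Press, 1978.
\bibitem[Hel07]{Hel} D. Helm, \emph{On maps between modular Jacobians and Jacobians of Shimura curves}, Israel J. Math. 160 (2007).
\bibitem[Hon70]{Hon} T. Honda, \emph{On the theory of commutative formal groups}, J. Math. Soc. Japan 22 (1970).
\bibitem[How04a]{How04a} B. Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. 140 (2004).
\bibitem[How04b]{How04b} B. Howard, \emph{Iwasawa theory of Heegner points on abelian varieties of $\mathrm{GL}_2$ type}, Duke Math. J. 124 (2004).
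\bibitem[How06]{How06} B. Howard, \emph{Bipartite Euler systems}, J. Reine Angew. Math. 597 (2006).
\bibitem[Kob03]{Kob} S. Kobayashi, \emph{Iwasawa theory for elliptic curves at supersingular primes}, Invent. Math. 152 (2003).
\bibitem[LN]{LN} A. Lei and P. Neamti, \emph{Anticyclotomic Iwasawa theory at potentially ordinary primes}, arXiv:2611.03195.
\bibitem[LZ]{LZ} A. Lei and L. Zhao, \emph{Kolyvagin's conjecture at non-ordinary primes}, arXiv:2609.13088.
\bibitem[LZZ18]{LZZ} Y. Liu, S. Zhang and W. Zhang, \emph{A $p$-adic Waldspurger formula}, Duke Math. J. 167 (2018).
\bibitem[Maz78]{Maz} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978).
\bibitem[MR07]{MR} B. Mazur and K. Rubin, \emph{Finding large Selmer rank via an arithmetic theory of local constants}, Ann. of Math. 166 (2007).
\bibitem[Nek06]{Nek} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
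\bibitem[OAI]{OAI} OpenAI, \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank}, preprint, 2026.
\bibitem[PR87]{PR} B. Perrin-Riou, \emph{Fonctions $L$ $p$-adiques, th\'eorie d'Iwasawa et points de Heegner}, Bull. Soc. Math. France 115 (1987).
\bibitem[PW11]{PW} R. Pollack and T. Weston, \emph{On anticyclotomic $\mu$-invariants of modular forms}, Compos. Math. 147 (2011).
\bibitem[Rub87]{Rub} K. Rubin, \emph{Local units, elliptic units, Heegner points and elliptic curves}, Invent. Math. 88 (1987).
\bibitem[Swe]{Swe} N. Sweeting, \emph{Kolyvagin's conjecture, bipartite Euler systems, and higher congruences of modular forms}, arXiv:2012.11771.
\bibitem[Zan]{Zan} M. Zanarella, \emph{On Howard's main conjecture and the Heegner point Kolyvagin system}, arXiv preprint, 2019.
\bibitem[Zha14]{Zha} W. Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. 2 (2014).
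\end{thebibliography}

\end{document}
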